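\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\cf}{\operatorname{cf}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Lev}{\operatorname{Lev}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Nonreflection of metrizability at $\aleph_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Above a strongly compact cardinal, the metrizability of a first countable space is decided by its small subspaces. We prove that this phenomenon cannot be brought down to $\aleph_2$. In ZFC there is a Moore space of size $\aleph_2$ which is not collectionwise Hausdorff, although all its subspaces of size $\aleph_1$ are metrizable and all its closed discrete sets of size $\aleph_1$ are separated. This answers questions of Hamburger and of Fleissner. We obtain similar spaces at every uncountable cardinal below the first weakly Mahlo. Then, assuming that the continuum is below the first weakly Mahlo, we show that reflection holds at $\kappa$ exactly when $\kappa$ is $\omega_1$-strongly compact.
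\end{abstract}

\maketitle

\section{Introduction}

Much of infinite combinatorics asks which properties of a structure can be read off from its small substructures. Large cardinals yield many theorems of this kind, and forcing often transfers them to $\aleph_2$; see \cite{Honzik} for a survey. For a given property, one would like to know how far down the transfer can go.

Metrizability is a classical test case. A subset of a space is \emph{separated} if its points have pairwise disjoint open neighborhoods. The space is \emph{collectionwise Hausdorff} (cwH) if every closed discrete set is separated, and \emph{${<}\kappa$-cwH} if this is true of the closed discrete sets of size less than $\kappa$. Metrizable spaces are cwH. The following two problems date from the 1970s.

\begin{itemize}
\item (Hamburger; see \cite{HJ}) Is there, in ZFC, a first countable nonmetrizable space all of whose subspaces of size at most $\aleph_1$ are metrizable?
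\item (Fleissner \cite{Fleissner}; see also \cite{Watson}) Is there, in ZFC, a first countable space which is ${<}\aleph_2$-cwH but not ${<}\aleph_3$-cwH?
\end{itemize}
The second is closely tied to the problem of computing the tightness of the square of the sequential fan with $\aleph_2$ spines \cite{EGKTT, LL, Walks}.

Here is some of what is known.
\begin{enumerate}
\item (Hajnal--Juh\'asz \cite{HJ}; Fleissner \cite{Fleissner}) Both kinds of space exist if there is a nonreflecting stationary subset of $\omega_2$ consisting of points of cofinality $\omega$.
\item (Todor\v{c}evi\'c; see \cite{Walks}) The principle $\square(\omega_2)$ also suffices. So a model without such spaces would require large cardinals.
\item (Shelah \cite{Shelah}) After a supercompact is Levy collapsed to $\aleph_2$, every locally countable, first countable, ${<}\aleph_2$-cwH space is cwH.
\item (Dow \cite{Dow}) A countably compact space is metrizable if its subspaces of size at most $\aleph_1$ are.
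\item (Dow--Tall--Weiss \cite{DTW}) After supercompact many Cohen reals are added, a first countable space is metrizable if its subspaces of size less than $2^{\aleph_0}$ are.
\end{enumerate}

There is also a positive result that needs no forcing. An uncountable cardinal $\kappa$ is \emph{$\omega_1$-strongly compact} if every $\kappa$-complete filter extends to a countably complete ultrafilter.

\begin{fact}[Bagaria--Magidor \cite{BM1, BM2}]\label{BM}
Let $\kappa$ be $\omega_1$-strongly compact.
\begin{enumerate}
\item For every set $D$ there is a countably complete fine ultrafilter on $\mathcal P_\kappa(D)$.
\item Every first countable nonmetrizable space has a nonmetrizable subspace of size less than $\kappa$.
\end{enumerate}
\end{fact}

To our knowledge, the problems of Hamburger and Fleissner have remained open. We show that in both cases the space exists. Call $X$ a \emph{$\kappa$-counterexample} if it is a zero-dimensional metacompact Moore space such that
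\begin{itemize}
\item $X$ is ${<}\kappa$-cwH, and all its subspaces of size less than $\kappa$ are metrizable;
\item $X$ is neither cwH nor normal, and hence is not metrizable.
\end{itemize}
Recall that Moore spaces are regular and first countable.

\begin{theorem}\label{main1}
For every $n\geq 1$ there is an $\aleph_n$-counterexample of size $\aleph_n$, and the square of the sequential fan with $\aleph_n$ spines has tightness $\aleph_n$.
\end{theorem}

The construction continues through singular cardinals and their successors.

\begin{theorem}\label{main2}
Let $\kappa$ be an uncountable cardinal such that no cardinal $\leq\kappa$ is weakly Mahlo. Then there is a $\kappa$-counterexample of size at most $\kappa^{\aleph_0}$.
\end{theorem}

Unless the continuum is very large, we can say exactly where reflection begins.

\begin{theorem}\label{main3}
Assume that no cardinal $\leq 2^{\aleph_0}$ is weakly Mahlo. For an uncountable cardinal $\kappa$ the following are equivalent.
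\begin{enumerate}
\item $\kappa$ is $\omega_1$-strongly compact.
\item Every first countable nonmetrizable space has a nonmetrizable subspace of size less than $\kappa$.
\item Every first countable ${<}\kappa$-cwH space is cwH.
\end{enumerate}
\end{theorem}

The model of Dow, Tall and Weiss shows that some hypothesis on the continuum is needed.

Our strategy comes from the proof by Hachtman and Sinapova \cite{HS} of the super tree property at the successor of a singular, which builds on Magidor and Shelah \cite{MS}. That proof has two steps. First the levels of a list are narrowed to one fixed width on a large set. Then a small family of global branches is produced which catches almost all of the remaining nodes. We carry out the same two steps with countable elementary submodels as levels and with finite width. The input is a hypothetical separation of our space, and the finitely many global objects are used to refute it. The resemblance is closest in Section 5, where the branches are ultrafilters.

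Several other ideas are borrowed. The passage between combinatorics, fans and Moore spaces in Section 3 is a version of the known one \cite{EGKTT, LL}. Our selections were suggested by the endowments of \cite{DTW}. The use of a least new ordinal in Section 4 follows Solovay's analysis of saturated ideals \cite{Solovay}, and the use of gaps in clubs recalls Hajnal's Ulam matrices \cite{Hajnal}.

Section 2 defines the combinatorial object we need, and Section 3 turns it into a space. Theorems \ref{main1} and \ref{main2} are proved in Section 4, and Theorem \ref{main3} in Section 5. Section 6 lists some questions.

\section{Preliminaries and notation}

\begin{definition}
A \emph{filtration} is a $\subseteq$-increasing sequence of sets $u=\la u(n)\mid n<\omega\ra$, with repetitions allowed. We write $u(\omega)=\bigcup_n u(n)$, and say that $u$ is a filtration \emph{of} $u(\omega)$. A \emph{selection} on a family $\A$ of filtrations is a function $g:\A\to\omega$. We write $u^g$ for the selected set $u(g(u))$.
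\end{definition}

\begin{definition}
Let $\kappa$ be an uncountable cardinal. Two families of filtrations $\A,\B$ form a \emph{$\kappa$-pair} if the following hold.
\begin{enumerate}
\item[(P1)] For every $\mathcal C\subseteq\A\cup\B$ with $|\mathcal C|<\kappa$, some point belongs to $u(\omega)$ for all $u\in\mathcal C$.
\item[(P2)] For all selections $g$ on $\A$ and $h$ on $\B$, there are $u\in\A$ and $v\in\B$ with $u^g\cap v^h=\emptyset$.
\end{enumerate}
The \emph{size} of the pair is $|\A|+|\B|$.
\end{definition}

An indexed family of sets is \emph{point-finite} if each point belongs to its members for only finitely many indices. Filters are proper. The letter $\chi$ stands for a sufficiently large regular cardinal. For countable $M\prec H_\chi$ we set $\xi_M=M\cap\omega_1$. Finite subsets of $M$ are elements of $M$, so by pressing down, any assignment of a finite subset of $M$ to stationarily many $M$ is constant on a stationary set.

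The \emph{sequential fan} $F_J$ is the set $(J\times\omega)\cup\{\infty\}$, where the points of $J\times\omega$ are isolated and the basic neighborhoods of $\infty$ are the sets $\{\infty\}\cup\{(j,n)\mid n\geq g(j)\}$ for $g:J\to\omega$. The \emph{tightness} of a space is the least infinite $\tau$ such that any point in the closure of a set is in the closure of a subset of size at most $\tau$.

For uncountable $\kappa$, let $\st(\kappa)$ be the least size of a stationary subset of $[\kappa]^{\aleph_0}$. Thus $\kappa\leq\st(\kappa)\leq\kappa^{\aleph_0}$.

\begin{fact}[Baumgartner--Taylor \cite{BT}]\label{BT}
$\st(\aleph_n)=\aleph_n$ for $1\leq n<\omega$.
\end{fact}

We also need to press down in several coordinates at once. Products are ordered coordinatewise.

\begin{lemma}\label{fodor}
Let $\lambda_0<\dots<\lambda_r$ be regular uncountable cardinals, and let $E_l\subseteq\lambda_l$ be stationary for $l\leq r$. Suppose that $f:\prod_l E_l\to\prod_l\lambda_l$ satisfies $f(\vec\alpha)_l<\alpha_l$ for all $\vec\alpha$ and $l$. Then there is $\vec\epsilon\in\prod_l\lambda_l$ such that
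\[
\{\vec\alpha\mid f(\vec\alpha)_l<\epsilon_l\text{ for all }l\leq r\}
\]
is cofinal in $\prod_l\lambda_l$.
\end{lemma}

\begin{proof}
For $r=0$ this is Fodor's lemma. Let $r>0$ and fix $\vec\alpha\in\prod_{l<r}E_l$. As $\alpha$ ranges over $E_r$, the first $r$ coordinates of $f(\vec\alpha,\alpha)$ take fewer than $\lambda_r$ values, and the last is regressive. So $f(\vec\alpha,\cdot)$ has a constant value $(f'(\vec\alpha),e(\vec\alpha))$ on an unbounded subset of $E_r$. There are fewer than $\lambda_r$ tuples $\vec\alpha$, so we can choose $\epsilon_r<\lambda_r$ above all the $e(\vec\alpha)$. The induction hypothesis, applied to $f'$, gives $\epsilon_0,\dots,\epsilon_{r-1}$.
\end{proof}

\section{Moore spaces and fans from a $\kappa$-pair}

\begin{prop}\label{space}
If $(\A,\B)$ is a $\kappa$-pair, then there is a $\kappa$-counterexample of size at most $|\A|+|\B|+\aleph_0$, and $F_\A\times F_\B$ has tightness at least $\kappa$.
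\end{prop}

\begin{proof}
Let
\[
E=\{(u,m,v,n)\in\A\times\omega\times\B\times\omega\mid u(m)\cap v(n)=\emptyset\},
\]
and let $X$ be the disjoint union of $\A$, $\B$ and $E$. The points of $E$ are isolated. The basic neighborhoods of $u\in\A$ and $v\in\B$ are, for $k<\omega$,
\begin{align*}
U_k(u)&=\{u\}\cup\{(u,m,v',n)\in E\mid m\geq k\},\\
U_k(v)&=\{v\}\cup\{(u',m,v,n)\in E\mid n\geq k\}.
\end{align*}
Basic neighborhoods of distinct points of $\A$ are disjoint, and likewise for $\B$. Since filtrations are increasing, for $u\in\A$ and $v\in\B$ we have
\begin{equation}\label{star}
U_k(u)\cap U_l(v)=\emptyset\iff u(k)\cap v(l)\neq\emptyset.\tag{$*$}
\end{equation}

Clearly $X$ is $T_1$. Given $u\in\A$, there is $k$ such that $u(k)$ meets $v(\omega)$ for every $v\in\B$. Otherwise $u$, together with one counterexample for each $k$, would violate (P1). So by \eqref{star}, $U_k(u)$ is clopen for all large $k$. The same holds for points of $\B$. Hence $X$ is zero-dimensional and regular.

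The covers $\{U_k(w)\mid w\in X\setminus E\}\cup\{\{e\}\mid e\in E\}$, for $k<\omega$, form a development. Indeed, the $k$-th star of $w\in X\setminus E$ is $U_k(w)$, and the $k$-th star of $(u,m,v,n)$ is a singleton once $k>m,n$. Every open cover has a refinement consisting of one basic neighborhood of each point, and no point lies in more than three of these. So $X$ is a metacompact Moore space.

Let $Z\subseteq X$ have size less than $\kappa$. By (P1) there are a point $x$ and integers $k_w$ with $x\in w(k_w)$ for all $w\in Z\setminus E$. By \eqref{star} the sets $U_{k_w}(w)$ are pairwise disjoint. Thus $Z$ is the topological sum of the spaces $Z\cap U_{k_w}(w)$ and some singletons. Each summand is a first countable $T_1$ space with at most one nonisolated point, and so is metrizable. Hence $Z$ is metrizable. If $Z$ is closed discrete, increase $k_w$ so that $U_{k_w}(w)\cap Z=\{w\}$. These sets and the singletons from $Z\cap E$ separate $Z$.

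On the other hand, $\A$ and $\B$ are disjoint closed sets whose union is closed discrete. By (P2) and \eqref{star} they do not have disjoint neighborhoods. So $X$ is neither normal nor cwH.

Finally, regard $E$ as a subset of $F_\A\times F_\B$. By (P2), $(\infty,\infty)$ is in its closure. Let $E'\subseteq E$ have size less than $\kappa$. By (P1) there are selections $g,h$ such that the sets $u^g$ and $v^h$, for $u,v$ occurring in $E'$, have a common point. The neighborhood of $(\infty,\infty)$ given by $g$ and $h$ misses $E'$.
\end{proof}

\section{Nonreflection below the first weakly Mahlo cardinal}

By Proposition \ref{space} and Fact \ref{BT}, Theorems \ref{main1} and \ref{main2} both follow from the next result.

\begin{theorem}\label{pair}
Let $\kappa$ be an uncountable cardinal such that no cardinal $\leq\kappa$ is weakly Mahlo. Then there is a $\kappa$-pair of size at most $\st(\kappa)$.
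\end{theorem}

Fix such a $\kappa$. For each nonzero limit ordinal $\gamma\leq\kappa$, choose a club $C_\gamma\subseteq\gamma$ of order type $\cf(\gamma)$. By the hypothesis on $\kappa$, we may arrange that when $\gamma$ is regular and uncountable, $C_\gamma$ consists of singular limit ordinals.

Fix $N\prec H_\chi$ of size $\kappa$ with $\kappa\cup\{\kappa,\vec C\}\subseteq N$. Fix a stationary $S\subseteq[N]^{\aleph_0}$ of size $\st(\kappa)$, all of whose members are elementary submodels of $N$ that have $\kappa$ and $\vec C$ as elements.

For $M\in S$, call $\gamma\in\kappa\setminus M$ \emph{$M$-critical} if for every $f:\kappa\to\kappa$ in $M$,
\[
f(\gamma)<\gamma\implies f(\gamma)\in M.
\]

\begin{lemma}\label{critical}
Let $M\in S$.
\begin{enumerate}
\item For every $\beta\in\kappa\setminus M$ there is $w:\kappa\to\kappa$ in $M$ such that $w(\beta)$ is $M$-critical.
\item Let $\gamma$ be $M$-critical, and let $\lambda\leq\kappa$ be the least ordinal of $M$ above $\gamma$. Then $\lambda$ is regular and uncountable, $\gamma$ is a limit ordinal, and $\cf(\gamma)\in M\cap\lambda$.
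\item If in (2) we have $\lambda=\omega_1$, then $\gamma=\xi_M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Among the $w\in M$ with $w(\beta)\notin M$, which include the identity, choose one minimizing $w(\beta)$. Since $M$ is closed under composition, $w(\beta)$ is $M$-critical.

(2) We have $M\cap\lambda\subseteq\gamma<\lambda$ and $\gamma\geq\xi_M$, so $\lambda$ is a limit ordinal greater than $\omega$. Suppose that $\cf(\lambda)<\lambda$. Then $\cf(\lambda)\in M\cap\lambda$, so
\[
\zeta:=\otp(C_\lambda\cap\gamma)<\cf(\lambda)<\gamma.
\]
By criticality $\zeta\in M$. But then the $\zeta$-th element of $C_\lambda$ lies in $M\cap[\gamma,\lambda)$, which is empty. So $\lambda$ is regular.

Next suppose that $\sigma:=\sup(C_\lambda\cap\gamma)<\gamma$. Then $\sigma\in M$, and the least element of $C_\lambda$ above $\sigma$ lies in $M\cap[\gamma,\lambda)$, again a contradiction. Hence $\gamma\in C_\lambda$, and so $\gamma$ is a singular limit ordinal. By criticality $\cf(\gamma)\in M$.

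(3) Here $C_\gamma$ has order type $\omega$, and by criticality its $k$-th element is in $M$ for each $k<\omega$. So $\gamma\leq\xi_M$, and equality follows.
\end{proof}

A \emph{label} is a triple $(w,\lambda,\theta)$, where $w:\kappa\to\kappa$ and $\theta<\lambda\leq\kappa$ are infinite regular cardinals. For $M\in S$, let $K_M(\lambda,\theta)$ be the set of $M$-critical $\gamma$ of cofinality $\theta$ such that $\lambda$ is the least ordinal of $M$ above $\gamma$. Fix a filtration $T_M$ of the set of labels in $M$, and a filtration $r_M$ of $M\cap\kappa$, both consisting of finite sets. Put
\[
u_M(n)=\bigcup\{w^{-1}[K_M(\lambda,\theta)]\mid (w,\lambda,\theta)\in T_M(n)\}.
\]
If $\beta,w\in M$ then $w(\beta)\in M$. Together with Lemma \ref{critical}, this shows that $u_M$ is a filtration of $\kappa\setminus M$.

The main lemma says that any selection from these filtrations is caught by finitely many functions.

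\begin{lemma}\label{catch}
Let $S'\subseteq S$ be stationary and let $g:S'\to\omega$. Then there are a finite set $\Y\subseteq N$ of functions from $\kappa$ to $\kappa$, models $M_i\in S'$ for $i<\omega_1$, and a point-finite family $\la D_i\mid i<\omega_1\ra$ of countable subsets of $\kappa$, such that for all $i$,
\[
u_{M_i}(g(M_i))\subseteq\bigcup_{y\in\Y}y^{-1}[D_i].
\]
\end{lemma}

We postpone its proof and derive the theorem.

\begin{proof}[Proof of Theorem \ref{pair}]
Let $\A=\{u_M\mid M\in S\}$. For $P\in S$ and a finite set $\Y\subseteq N$ of functions from $\kappa$ to $\kappa$, let
\[
v_{P,\Y}(n)=\{\beta<\kappa\mid\text{for all }y\in\Y,\ y(\beta)\notin P\setminus r_P(n)\}.
\]
As $\Y$ is finite, $v_{P,\Y}$ is a filtration of $\kappa$. Let $\B$ be the set of all these filtrations. Both $\A$ and $\B$ have size at most $\st(\kappa)$. Fewer than $\kappa$ countable sets cannot cover $\kappa$, so (P1) holds.

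For (P2), let $g$ and $h$ be selections on $\A$ and $\B$. Apply Lemma \ref{catch} to the map $M\mapsto g(u_M)$ on $S$, obtaining $\Y$, $M_i$ and $D_i$. Choose $P\in S$ with $\bigcup_{i<\omega}D_i\subseteq P$, and let $v=v_{P,\Y}$. The set $r_P(h(v))$ is finite, so it is disjoint from $D_i$ for some $i<\omega$. If $\beta\in u_{M_i}^g$, then for some $y\in\Y$ we have
\[
y(\beta)\in D_i\subseteq P\setminus r_P(h(v)),
\]
and so $\beta\notin v^h$. Thus $u_{M_i}^g\cap v^h=\emptyset$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{catch}]
We first narrow the labels. Shrinking $S'$, we may assume that $T_M(g(M))$ is the same finite set $T$ for all $M\in S'$. Let $\Lambda$ consist of $\omega_1$ and the second coordinates of the labels in $T$.

For $\lambda\in\Lambda\setminus\{\omega_1\}$, let $\theta_\lambda$ be the maximum of $\omega_1$ and all $\theta$ such that some label $(w,\lambda,\theta)$ is in $T$. Then $\theta_\lambda<\lambda$, so
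\[
E_\lambda=\{\alpha<\lambda\mid\cf(\alpha)=\theta_\lambda\}
\]
is stationary in $\lambda$. Let $E_{\omega_1}=\omega_1\setminus\{0\}$.

For each $\vec\alpha\in\prod_{\lambda\in\Lambda}E_\lambda$, choose $M_{\vec\alpha}\in S'$ containing all the coordinates of $\vec\alpha$. Set $f(\vec\alpha)_{\omega_1}=0$, and for $\lambda>\omega_1$ set
\[
f(\vec\alpha)_\lambda=\sup(M_{\vec\alpha}\cap\alpha_\lambda).
\]
This is less than $\alpha_\lambda$, because $\alpha_\lambda$ has uncountable cofinality. Let $\vec\epsilon$ be given by Lemma \ref{fodor}.

By recursion on $i<\omega_1$ we can now choose $\vec\alpha^i$ and $M_i=M_{\vec\alpha^i}$ so that for all $\lambda\in\Lambda$:
\begin{enumerate}
\item[(a)] $\alpha^i_\lambda>\epsilon_\lambda$, and $\alpha^i_\lambda>\sup(M_j\cap\lambda)$ for all $j<i$;
\item[(b)] if $\lambda>\omega_1$, then $M_i\cap\alpha^i_\lambda\subseteq\epsilon_\lambda$.
\end{enumerate}
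Let
\[
D_i=\{\xi_{M_i}\}\cup\bigcup_{\lambda\in\Lambda\setminus\{\omega_1\}}\bigl(M_i\cap[\alpha^i_\lambda,\lambda)\bigr).
\]
By (a), the ordinals $\xi_{M_i}$ are distinct, and for each fixed $\lambda$ the sets $M_i\cap[\alpha^i_\lambda,\lambda)$ are pairwise disjoint. Since $\Lambda$ is finite, $\la D_i\mid i<\omega_1\ra$ is point-finite.

To each label $t=(w,\lambda,\theta)\in T$ we attach a function $y_t\in N$. If $\lambda=\omega_1$, let $y_t=w$. If $\lambda>\omega_1$, let
\[
y_t(\beta)=\min(C_{w(\beta)}\setminus\epsilon_\lambda)
\]
when $w(\beta)$ is a limit ordinal above $\epsilon_\lambda$, and $y_t(\beta)=0$ otherwise. Let $\Y=\{y_t\mid t\in T\}$. It remains to check the following.

\begin{claim}
If $t=(w,\lambda,\theta)\in T$ and $w(\beta)\in K_{M_i}(\lambda,\theta)$, then $y_t(\beta)\in D_i$.
\end{claim}

Let $\gamma=w(\beta)$. If $\lambda=\omega_1$, then $\gamma=\xi_{M_i}$ by Lemma \ref{critical}(3), and we are done. Suppose that $\lambda>\omega_1$, and write $\alpha=\alpha^i_\lambda$. As $\alpha\in M_i\cap\lambda$, we have $\epsilon_\lambda<\alpha<\gamma$. Moreover
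\[
\otp(C_\gamma\cap\alpha)<\theta\leq\cf(\alpha),
\]
so $\sigma:=\sup(C_\gamma\cap\alpha)<\alpha$. By criticality $\sigma\in M_i$, and then $\sigma<\epsilon_\lambda$ by (b). So $C_\gamma$ has no elements in $[\epsilon_\lambda,\alpha)$, which gives
\[
y_t(\beta)=\min(C_\gamma\setminus\alpha).
\]
The right side is an ordinal below $\gamma$, computed from $\gamma$ by a function in $M_i$. By criticality it belongs to $M_i\cap[\alpha,\lambda)\subseteq D_i$. This proves the claim, and with it the lemma.
\end{proof}

For the next section we record a consequence in the style of the $\Delta$-system lemma.

\begin{cor}\label{root}
Let $Z$ be a set such that no cardinal $\leq|Z|$ is weakly Mahlo, and let $g$ be a selection on the family of all filtrations of $Z$. Then there are $n<\omega$, a finite $R\subseteq Z$, and filtrations $u_i$ of $Z$ for $i<\omega_1$, such that $g(u_i)=n$ for all $i$, and $\la u_i(n)\setminus R\mid i<\omega_1\ra$ is point-finite.
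\end{cor}

\begin{proof}
If $Z$ is countable, take a filtration $u$ of $Z$ by finite sets, and let $u_i=u$ and $R=u^g$. Otherwise we may assume that $Z=\kappa$. For $M\in S$, the sets $u^+_M(k)=u_M(k)\cup r_M(k)$ form a filtration of $\kappa$. There are $n$, $R$ and a stationary $S'\subseteq S$ such that $g(u^+_M)=n$ and $r_M(n)=R$ for all $M\in S'$. Apply Lemma \ref{catch} to $S'$ and the constant function $n$, and put $u_i=u^+_{M_i}$. Then $u_i(n)\setminus R\subseteq\bigcup_{y\in\Y}y^{-1}[D_i]$. The sets on the right form a point-finite family, because $\Y$ is finite.
\end{proof}

\section{Reflection and $\omega_1$-strong compactness}

We now pass from the filter of co-countable sets to an arbitrary filter. The level associated with a countable model will be a set of ultrafilters on that model, of size at most $2^{\aleph_0}$. Corollary \ref{root} narrows each level to a finite set. Then, as in \cite{HS}, we read off branches from a single level of an ultrapower, and they catch almost all of the narrowed levels.

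\begin{theorem}\label{filter}
Assume that no cardinal $\leq 2^{\aleph_0}$ is weakly Mahlo. If the uncountable cardinal $\kappa$ is not $\omega_1$-strongly compact, then there is a $\kappa$-pair.
\end{theorem}

\begin{proof}
Let $\F$ be a $\kappa$-complete filter on a set $I$ which does not extend to a countably complete ultrafilter. Let $\A$ be the set of filtrations $u$ with $u(\omega)\in\F$, and let $\B$ be the set of filtrations of $I$. Then (P1) holds by $\kappa$-completeness.

Fix selections $g$ on $\A$ and $h$ on $\B$. It is enough to find $a_j\in\A$, for $j<\omega$, such that $\la a_j^g\mid j<\omega\ra$ is point-finite. For then
\[
v(n)=I\setminus\bigcup_{j\geq n}a_j^g
\]
defines a member of $\B$, and $v^h$ is disjoint from $a_j^g$ for $j=h(v)$.

For countable $M\prec H_\chi$ with $I\in M$, let $I_M=\bigcap(\F\cap M)$, so that $I_M\in\F$. Define
\begin{align*}
p_M(x)&=\{A\in M\cap\mathcal P(I)\mid x\in A\},\\
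\Lev_M&=\{p_M(x)\mid x\in I_M\},\\
Y_M&=\{x\in I_M\mid w(x)<\xi_M\text{ for all }w:I\to\omega_1\text{ in }M\}.
\end{align*}
The set $\Lev_M$ is nonempty and has size at most $2^{\aleph_0}$.

\begin{claim}\label{exit}
If $x\in I_M\setminus Y_M$, then $w(x)=\xi_M$ for some $w:I\to\omega_1$ in $M$.
\end{claim}

\begin{proof}
In $M$ there is a sequence of surjections $e_\gamma:\omega\to\gamma+1$, for $\gamma<\omega_1$. Take $w_0\in M$ with $w_0(x)\geq\xi_M$, and $k<\omega$ with $e_{w_0(x)}(k)=\xi_M$. Let $w(x')=e_{w_0(x')}(k)$ for $x'\in I$.
\end{proof}

Let $W_M$ be a filtration, by finite sets, of the set of functions from $I$ to $\omega_1$ that belong to $M$. For a filtration $u$ of $\Lev_M$, define
\[
a_{M,u}(n)=\bigcup_{w\in W_M(n)}w^{-1}\{\xi_M\}\ \cup\ \{x\in Y_M\mid p_M(x)\in u(n)\}.
\]
By Claim \ref{exit}, $a_{M,u}(\omega)\supseteq I_M$, so $a_{M,u}\in\A$.

Apply Corollary \ref{root} to $\Lev_M$ and the selection $u\mapsto g(a_{M,u})$. We get an integer $n_M$, a finite set $R_M\subseteq\Lev_M$, which we may take to be nonempty, and filtrations $u_{M,i}$ for $i<\omega_1$. Write $a_{M,i}$ for $a_{M,u_{M,i}}$, so that $g(a_{M,i})=n_M$.

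Define $z_M:I\to\omega_1$ by letting $z_M(x)$ be the largest $i$ such that $p_M(x)\in u_{M,i}(n_M)\setminus R_M$, and $0$ if there is no such $i$. This makes sense by point-finiteness. For every $i<\omega_1$ we then have
\begin{equation}\label{three}
\begin{split}
a_{M,i}^g\subseteq{}&\bigcup_{w\in W_M(n_M)}w^{-1}\{\xi_M\}\ \cup\ \{x\in I\mid p_M(x)\in R_M\}\\
&\cup\ \{x\in Y_M\mid z_M(x)\geq i\}.
\end{split}\tag{$\dagger$}
\end{equation}

There is a stationary set $S^*\subseteq[H_\chi]^{\aleph_0}$ of models $M$ on which $W_M(n_M)$ has a constant value $W$ and $|R_M|$ has a constant value $r$. For $M\in S^*$, enumerate $R_M$ as $\{p^M_t\mid t<r\}$. Let $\mathcal D$ be an ultrafilter on $S^*$ which contains $\{M\in S^*\mid b\in M\}$ for every $b\in H_\chi$.

\begin{claim}\label{branches}
There is a decreasing sequence $\la A_j\mid j<\omega\ra$ of subsets of $I$, with empty intersection, such that for each $j$,
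\[
\{M\in S^*\mid A_j\in p\text{ for all }p\in R_M\}\in\mathcal D.
\]
\end{claim}

\begin{proof}
For $t<r$, let
\[
\mathcal U_t=\{A\subseteq I\mid\{M\in S^*\mid A\in p^M_t\}\in\mathcal D\}.
\]
Each $p^M_t$ is an ultrafilter on the Boolean algebra $M\cap\mathcal P(I)$ and contains $\F\cap M$. Every subset of $I$ belongs to $\mathcal D$-almost every $M$. So $\mathcal U_t$ is an ultrafilter on $I$ extending $\F$.

By the choice of $\F$, $\mathcal U_t$ is not countably complete. So it contains a decreasing sequence $\la A^t_j\mid j<\omega\ra$ with empty intersection. Let $A_j=\bigcup_{t<r}A^t_j$. Since $r$ is finite, $\bigcap_jA_j=\emptyset$. Each $A_j$ belongs to all of the $\mathcal U_t$, which gives the claim.
\end{proof}

By recursion choose $M_j\in S^*$, for $j<\omega$, so that $A_j\in p$ for all $p\in R_{M_j}$, and so that $\xi_{M_l},z_{M_l}\in M_j$ for all $l<j$. At each step, $\mathcal D$-almost every model will do. Let $i=\sup_j\xi_{M_j}<\omega_1$, and put $a_j=a_{M_j,i}$. By \eqref{three},
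\[
a_j^g\subseteq\bigcup_{w\in W}w^{-1}\{\xi_{M_j}\}\ \cup\ A_j\ \cup\ \{x\in Y_{M_j}\mid z_{M_j}(x)\geq i\}.
\]

We check that each of the three terms gives a point-finite family as $j$ varies. For the first, $W$ is finite and the $\xi_{M_j}$ are distinct. For the second, the $A_j$ decrease to the empty set. The sets in the third term are pairwise disjoint: if $l<j$ and $x\in Y_{M_j}$, then $z_{M_l}(x)<\xi_{M_j}\leq i$, because $z_{M_l}\in M_j$. So $\la a_j^g\mid j<\omega\ra$ is point-finite, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
If (1) fails, then Theorem \ref{filter} and Proposition \ref{space} give a $\kappa$-counterexample, so (2) and (3) both fail.

Assume (1). Then (2) holds by Fact \ref{BM}. For (3), let $D$ be a closed discrete subset of a first countable ${<}\kappa$-cwH space, and fix a neighborhood base $\la V_n(d)\mid n<\omega\ra$ at each $d\in D$. For $b\in\mathcal P_\kappa(D)$, choose $g_b:b\to\omega$ so that the sets $V_{g_b(d)}(d)$, $d\in b$, are pairwise disjoint. Take a countably complete fine ultrafilter on $\mathcal P_\kappa(D)$, and let $g(d)$ be the value of $g_b(d)$ for almost every $b$. On any two points of $D$, $g$ agrees with some $g_b$. So the sets $V_{g(d)}(d)$ separate $D$.
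\end{proof}

Putting Theorems \ref{main2} and \ref{main3} together, we get a statement with no hypothesis on cardinal arithmetic.

\begin{cor}
Let $\kappa$ be uncountable, and suppose that every first countable nonmetrizable space has a nonmetrizable subspace of size less than $\kappa$. Then either $\kappa$ is $\omega_1$-strongly compact, or there is a weakly Mahlo cardinal $\leq\min(\kappa,2^{\aleph_0})$.
\end{cor}

\section{Open problems}

In the model of Dow, Tall and Weiss the continuum carries a countably complete $\aleph_1$-saturated ideal, which is far more than being weakly Mahlo. A positive answer to the first question would close this gap.

\begin{question}
Suppose that every first countable ${<}\kappa$-cwH space is cwH. Does every $\kappa$-complete filter extend to a countably complete $\aleph_1$-saturated filter?
\end{question}

The space of Theorem \ref{main2} has the least possible size whenever $\st(\kappa)=\kappa$. Under GCH this includes $\aleph_{\omega+1}$ and the singular cardinal $\aleph_{\omega_1}$.

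\begin{question}
Is it provable in ZFC that for every regular uncountable $\kappa$ below the first weakly Mahlo cardinal, there is a $\kappa$-counterexample of size $\kappa$?
\end{question}

Finally, all of our spaces have point-countable bases.

\begin{question}
Is there, in ZFC, a first countable regular space with no point-countable base, all of whose subspaces of size at most $\aleph_1$ are metrizable?
\end{question}

\end{document}
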